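\documentclass[10pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\tM}{\widetilde{\mathcal{M}}}
\newcommand{\oM}{\overline{\mathcal{M}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\LL}{\mathfrak{L}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Tw}{\mathrm{Tw}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
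\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Monodromy groups of orbit closures]{Classification of monodromy groups of orbit closures: arithmeticity in higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to finite index, the monodromy group of every $\GL^+(2,\R)$-orbit closure of translation surfaces on the absolute part of its tangent bundle. If the orbit closure has rank $r$ and field of definition $k$, this group is commensurable to $\Sp(2r,\OO_k)$, unless $r=1$ and it is a Fuchsian lattice. In particular, it is arithmetic for every orbit closure of rank at least two.
\end{abstract}

\maketitle

\section{Introduction}

Zorich conjectured that the Rauzy--Veech group of a component of a stratum of translation surfaces is Zariski-dense in the symplectic group \cite{Zor99}. Avila, Matheus and Yoccoz \cite{AMY18} proved this for hyperelliptic components and Guti\'errez-Romo \cite{Gut19} proved it in general. They obtained much more than density: these groups, and hence the monodromy groups containing them, have finite index in $\Sp(2g,\Z)$. They therefore have property (T) for $g\geq 2$, which is a key input in Magee's uniform spectral gap for congruence covers \cite{Mag19}.

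Strata are only the largest orbit closures of the $\GL^+(2,\R)$-action. Every orbit closure $\M$ is locally a linear subspace in period coordinates \cite{EMM15}. The image of this subspace in absolute cohomology is the complexification of a real symplectic space $V$ of dimension $2r$, defined over a totally real number field $k$. The integer $r$ is the \emph{rank} of $\M$ and $k$ is its \emph{field of definition}. The fundamental group of $\M$ acts on $V$ through the \emph{monodromy group} $\Gamma$. This group lies in the arithmetic group $\Sp(V_\OO)$ preserving a lattice over the ring of integers $\OO$ of $k$.

Zariski-density of $\Gamma$ is known in this generality, by the work of Filip \cite{Fil17} and of Eskin, Filip and Wright \cite{EFW18}. Arithmeticity can fail: the Veech group of a Teichm\"uller curve with $k\neq\Q$ has infinite index in the Hilbert modular group \cite{McM03}. To our knowledge, the published proofs of arithmeticity treat particular families through explicit generators. This approach is not available in general, as orbit closures have not been classified.

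In this article we show that Fuchsian groups are the only obstruction.

\begin{thm}\label{thm:main}
Let $\M$ be an orbit closure of rank $r$ and field of definition $k$ in any stratum of translation surfaces, possibly with marked points. Exactly one of the following holds:
\begin{enumerate}
\item $\Gamma$ has finite index in $\Sp(V_\OO)$, so it is commensurable to $\Sp(2r,\OO)$;
\item $r=1$, $k\neq\Q$, and $\Gamma$ is a lattice in $\Sp(V)\cong\SL(2,\R)$.
\end{enumerate}
\end{thm}

No hypothesis is made on the degree of $k$ or on the relative periods. The theorem applies, for instance, to the loci of orientation covers of quadratic differentials, for which Zariski-density is proved in \cite{BDGGS}, and to the rank two loci of Eskin, McMullen, Mukamel and Wright \cite{EMMW20}. By Kazhdan's theorem and the congruence subgroup theorem \cite{BMS67}, we obtain:

\begin{cor}
If $r\geq 2$, then $\Gamma$ has property (T) and contains a principal congruence subgroup of $\Sp(V_\OO)$.
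\end{cor}

We also prove arithmeticity on the whole tangent space, relative periods included (Theorem~\ref{thm:relative}). We do not compute the index of $\Gamma$. Nor do we treat the symplectic complement of $V$, which is the subject of Sarnak's question on thin Kontsevich--Zorich monodromy (see \cite{HM20}).

Most of the article deals with the case $r\geq 2$. Twists in cylinders provide many transvections, but groups generated by transvections can be thin. As in the criterion of Singh and Venkataramana \cite{SV14}, what is needed is an element of a Heisenberg group which is not central. We find it in Proposition~\ref{prop:heisenberg} as follows. We collapse saddle connections until a rank one family with a free relative period remains. Moving this period produces infinitely many cylinder decompositions with core curves in one isotropic plane. As $\M$ is algebraic, two of them differ by a monodromy element, and this element separates the Heisenberg part of a twist from the rest. To pass from one such element to a lattice over $\OO$, we apply the Perron--Frobenius theorem at each vertex of a polytope of saddle connection lengths. Zariski-density is not used. The case $r=1$ follows from a maximum principle along a cusp.

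Several ingredients have earlier sources. Wright's work on cylinder deformations \cite{Wri15} is used throughout, and Lemma~\ref{lem:periodic} adapts his proof of complete periodicity in rank one. Our degenerate surfaces are an elementary substitute for the boundary of Mirzakhani and Wright \cite{MW17}. Infinite cascades of cylinder decompositions along relative deformations were studied by McMullen \cite{McM15} and by Hooper and Weiss \cite{HW18}. Ygouf \cite{Ygo23} used cylinder twists to study isoperiodic leaves in rank one. The Perron--Frobenius argument is the usual one for the Thurston--Veech construction.

The article is organized as follows. Section~\ref{sec:background} contains the background and three general lemmas, and Section~\ref{sec:degenerate} introduces degenerate surfaces. In Sections~\ref{sec:heisenberg} and~\ref{sec:arithmetic} we prove Theorem~\ref{thm:main} for $r\geq 2$, by generating first a Heisenberg element and then a finite-index subgroup. Section~\ref{sec:rankone} treats rank one and Section~\ref{sec:relative} treats relative cohomology.

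\section{Monodromy groups}\label{sec:background}

\subsection{Orbit closures}

Let $S$ be a closed oriented surface and let $\Sigma\subseteq S$ be the nonempty finite set of zeros and marked points. An orbit closure is the image of a proper immersion of a connected orbifold which is locally defined by real linear equations in period coordinates \cite{EMM15}. It is algebraic \cite{Fil16b}. We write $\M$ for the source of this immersion, and we pass to a connected finite cover on which the points of $\Sigma$ are labelled and a level three structure is given. Then $\M$ is a smooth quasi-projective variety. This replaces monodromy groups by finite-index subgroups, which does not affect our statements. The unit-area locus of $\M$ carries a finite $\SL(2,\R)$-invariant measure in the Lebesgue class.

Let $\tM$ be the universal cover of $\M$ and let $\Pi$ be its deck group. The points of $\tM$ are translation surfaces marked by $(S,\Sigma)$, and $\Pi$ acts through mapping classes fixing $\Sigma$ pointwise. There is a subspace $T\subseteq H^1(S,\Sigma;\R)$ such that the periods
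\[
X\mapsto x+iy\in T\otimes\C
\]
are local coordinates on $\tM$. By properness, a path of marked translation surfaces in the stratum which starts at a point of $\tM$ and has periods in $T\otimes\C$ lifts to $\tM$.

Let $p\colon H^1(S,\Sigma)\to H^1(S)$ be the natural map and put $V=p(T)$. We write $\langle\cdot,\cdot\rangle$ for the intersection form and for its pullback by $p$, so the area of $X$ is $\langle x,y\rangle$. We use the following facts.
\begin{itemize}
\item The space $V$ is symplectic \cite{AEM17}.
\item The spaces $T$ and $V$ are defined over a number field $k$, and the conjugates $V^\sigma$ by the embeddings $\sigma$ of $k$ are in direct sum \cite{Wri14}.
\item The field $k$ is totally real, and each $V^\sigma$ is a variation of Hodge substructure of $H^1$ \cite{Fil16a,Fil16b}.
\end{itemize}
A subscript $k$ denotes the $k$-points of a subspace, and $V_\OO=V\cap H^1(S;\OO)$. The group $\Gamma\subseteq\Sp(V_\OO)$ is the image of $\Pi$.

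We identify the Lie algebra of $\Sp(V)$ with $\Sym^2V$ by
\[
(ab)(v)=\langle v,a\rangle b+\langle v,b\rangle a.
\]
If $I\subseteq V_k$ is isotropic, then $\nn(I)=I\cdot I^\perp\subseteq\Sym^2V_k$ is the Lie algebra of the unipotent radical of its stabilizer. It is a Heisenberg algebra when $I$ is a line.

\begin{defn}
We denote by $\LL$ the set of nilpotent elements $\nu\in\Sym^2V_k$ such that $\exp(m\nu)\in\Gamma$ for some integer $m\geq 1$.
\end{defn}

The set $\LL$ is invariant under $\Gamma$. By the Malcev correspondence, $\LL\cap\nn(I)$ is a Lie algebra over $\Q$ for every isotropic subspace $I$.

\subsection{Dehn twists}

An oriented closed curve $\gamma\subseteq S\setminus\Sigma$ has a dual class $\gamma^*\in H^1(S,\Sigma;\Z)$, normalized by $\langle\zeta,\gamma^*\rangle=\zeta(\gamma)$. We define its \emph{class} $[\gamma]\in V_k$ by
\[
v(\gamma)=\langle v,[\gamma]\rangle\quad\text{for all }v\in V.
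\]
Horizontal curves are oriented to the right and vertical curves upwards. If $X$ is horizontally periodic, with core curves $\gamma_i$ and heights $h_i$, then $y=\sum h_i\gamma_i^*$. If it is vertically periodic, with core curves $\gamma'_l$ and widths $a_l$, then $x=-\sum a_l\gamma_l'^*$.

Two parallel cylinders on $X\in\tM$ are \emph{equivalent} if the classes of their core curves are proportional. The factor is then positive. We use the cylinder deformation theorem in the following form.

\begin{thm}[{Wright \cite{Wri15}; see also \cite{MW17}}]\label{thm:wright}
Let $\CC$ be an equivalence class of parallel cylinders on $X\in\tM$, with core curves $\gamma_i$, heights $h_i$ and circumferences $\ell_i$. Then the \emph{twist vector} $\sigma_\CC=\sum h_i\gamma_i^*$ belongs to $T$. Moreover, there are positive integers $t_i$ such that $\sum t_i\ell_i\gamma_i^*\in T$, and the product of the $t_i$-th powers of the Dehn twists along the $\gamma_i$ is induced by an element of $\Pi$.
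\end{thm}

Let $w\in V_k$ span the line containing the $[\gamma_i]$. Then $p(\sigma_\CC)=\sum h_i[\gamma_i]$ is a nonzero multiple of $w$. The logarithm of the multitwist is, up to sign, the map
\begin{equation}\label{eq:N}
N(v)=\sum_i t_i\,v(\gamma_i)\,p(\gamma_i^*).
\end{equation}
It preserves $V$, where it equals $\alpha\langle\cdot,w\rangle w$ for some $\alpha\in k^\times$. In particular, $\alpha w^2\in\LL$.

\subsection{General properties of orbit closures}

Smillie and Weiss \cite{SW04} proved that the closure of every horocycle orbit contains a horizontally periodic surface. This gives a criterion for periodicity, which of course holds in the vertical direction as well.

\begin{lem}\label{lem:periodic}
Let $X\in\tM$ and let $Z_X\subseteq T$ be the space of classes vanishing on all horizontal saddle connections of $X$. If $p(Z_X)$ is isotropic, then $X$ is horizontally periodic.
\end{lem}

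\begin{proof}
There are $\Pi$-translates $X_n$ of points of the horocycle orbit of $X$ which converge in $\tM$ to a horizontally periodic surface $X_\infty$. Each $p(Z_{X_n})$ is isotropic. The horizontal saddle connections of $X_n$ have bounded length. So, after passing to a subsequence, each of them is homologous to a sum of horizontal saddle connections of $X_\infty$.

It follows that $Z_{X_n}$ contains the twist vector $\sigma_\CC$ of every horizontal equivalence class $\CC$ of $X_\infty$. It also contains the imaginary part $y_n$ of the periods of $X_n$. Hence
\[
0=\langle y_n,\sigma_\CC\rangle=\sum h_i\,y_n(\gamma_i).
\]
All terms have the same sign, so they vanish. Thus the horizontal cylinders of $X_\infty$ persist on $X_n$ as horizontal cylinders, and their total area tends to the area of $X$. The horocycle flow preserves the total area of horizontal cylinders, so they fill $X$.
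\end{proof}

\begin{lem}\label{lem:oneclass}
Some $X\in\tM$ is horizontally periodic and has a single equivalence class of horizontal cylinders.
\end{lem}

\begin{proof}
Take a horizontally periodic $X$ with the least possible number of equivalence classes, and suppose that there are at least two. Let $\CC$ be one of them and let $C\subsetneq X$ be the closure of its union. Every non-horizontal saddle connection $d\subseteq C$ satisfies $\sigma_\CC(d)\neq 0$. After replacing $x$ by $x+\theta\sigma_\CC$ for a generic $\theta$, the set $C$ therefore contains no vertical saddle connection. Then it contains no infinite vertical ray either. Indeed, such a ray would determine a vertical cylinder or minimal component inside $C$, whose boundary would consist of vertical saddle connections.

By compactness, $|x(d)|$ is bounded away from zero on the saddle connections $d\subseteq C$. So the path $x+i(y-t\sigma_\CC)$, which shrinks the heights in $\CC$, converges in the stratum as $t\to 1$. The limit is horizontally periodic and has fewer equivalence classes, a contradiction.
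\end{proof}

The next lemma is the only use of algebraicity in the case $r\geq 2$. Hyperbolic lengths refer to the complete hyperbolic metric of $X\setminus\Sigma$.

\begin{lem}\label{lem:finite}
Fix $K>0$ and $m\geq 1$. Consider the $m$-tuples of isotopy classes of oriented simple closed curves in $S\setminus\Sigma$ which all have hyperbolic length at most $K$ on some common surface $X\in\tM$. These tuples form finitely many $\Pi$-orbits.
\end{lem}

\begin{proof}
Choose a normal projective compactification $\oM$ of $\M$ to which the map to the moduli space of pointed curves extends, with values in the Deligne--Mumford compactification. Let $z\in\oM$. By normality, $z$ has arbitrarily small open neighbourhoods $U$ with $U\cap\M$ connected. Let $\widetilde U$ be a component of the preimage of $U\cap\M$ in $\tM$.

Take $U$ small. Then, throughout $\widetilde U$, the curves of a fixed multicurve (those pinched at $z$) are very short, and the complementary pieces stay close to fixed marked hyperbolic surfaces. By the collar lemma, a geodesic of length at most $K$ does not cross this multicurve. Hence only finitely many curves have length at most $K$ somewhere on $\widetilde U$. Finitely many sets $U$ cover $\oM$, and the $\Pi$-translates of the corresponding sets $\widetilde U$ cover $\tM$.
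\end{proof}

\section{Degenerate surfaces}\label{sec:degenerate}

\begin{defn}
A \emph{degenerate surface} is a pair $(X,\xi)$, where $X\in\tM$ is horizontally periodic and $\xi\in T$ is nonnegative on all horizontal saddle connections and positive on all horizontal core curves. We denote by $\E$ the set of horizontal saddle connections on which $\xi$ vanishes, and we put
\[
Z(\xi)=\{\zeta\in T\mid\zeta(s)=0\text{ for all }s\in\E\}.
\]
\end{defn}

Let $x+iy$ be the periods of $X$. Replacing $x$ by $\xi$ in each horizontal cylinder, and gluing along the saddle connections which do not belong to $\E$, we obtain a translation surface $Y(\xi)$ with marked points. It may be disconnected. Its area is $\langle\xi,y\rangle>0$, and both $\xi$ and $y$ belong to $Z(\xi)$. A closed vertical leaf of $Y(\xi)$ avoiding the marked points defines a curve in $S\setminus\Sigma$.

Replacing $\xi$ by $\xi+\theta y$ shears $Y(\xi)$ and changes neither $\E$ nor $Z(\xi)$. By Masur's theorem on the density of cylinder directions \cite{Mas86}, we can choose $\theta$ so that the sheared surface has a vertical cylinder.

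The surface $Y(\xi)$ need not belong to $\M$, but its vertical foliation is realized in $\M$.

\begin{lem}\label{lem:realize}
Let $(X,\xi)$ be a degenerate surface. For every small $\varepsilon>0$ there is $X'\in\tM$, with periods $\xi+i(y-\varepsilon x)$, such that:
\begin{enumerate}
\item each $s\in\E$ is a vertical saddle connection of $X'$ of length $\varepsilon x(s)$;
\item the other vertical saddle connections $d$ of $X'$ do not depend on $\varepsilon$, and they satisfy $y(d)>0$;
\item the vertical cylinders of $X'$ and of $Y(\xi)$ have the same core curves, and $X'$ is vertically periodic if and only if $Y(\xi)$ is.
\end{enumerate}
\end{lem}

\begin{proof}
Triangulate each horizontal cylinder of $X$ by saddle connections crossing it, oriented upwards. As $\xi$ is positive on core curves, after applying Dehn twists to the triangulation we may assume that $\xi(d)>0$ for every crossing edge $d$. Each triangle has a horizontal side $s$ and a crossing side $d$. It is positively oriented for periods $x'+iy'$ when $x'(s)y'(d)-y'(s)x'(d)>0$.

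First move linearly from $x+iy$ to $(\xi+\varepsilon x)+iy$. This only deforms the cylinders. Then follow the path
\[
(\xi+\varepsilon x\cos\phi)+i(y-\varepsilon x\sin\phi),\qquad 0\leq\phi\leq\pi/2.
\]
If $s\notin\E$, the determinant above is $\xi(s)y(d)+O(\varepsilon)$. If $s\in\E$, it equals
\[
\varepsilon x(s)\bigl(y(d)\cos\phi+\xi(d)\sin\phi\bigr).
\]
Both are positive, so the path stays in the stratum and lifts to $\tM$. Its endpoint $X'$ satisfies (1).

The vertical foliation of $X'$ is determined by the triangulation and by $\xi$. Call a triangle \emph{thin} if it has a side in $\E$. The surface $Y(\xi)$ is obtained from $X'$ by collapsing the thin triangles along vertical leaves and separating the result at the vertices. This gives (3) and the first part of (2). Finally, $y$ measures vertical length in $Y(\xi)$. A vertical saddle connection which is not in $\E$ starts inside a triangle which is not thin, so $y$ is positive on it.
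\end{proof}

\begin{lem}\label{lem:vertical}
Let $(X,\xi)$ be a degenerate surface. Every vertical core curve $\gamma'$ of $Y(\xi)$ satisfies $[\gamma']\in p(Z(\xi))$, $\xi(\gamma')=0$ and $y(\gamma')>0$. If the intersection form has rank two on $Z(\xi)$ and $Y(\xi)$ has a vertical cylinder, then $Y(\xi)$ is vertically periodic.
\end{lem}

\begin{proof}
Vertical cylinders of $X'$ do not cross $\E$, so the twist vectors of their equivalence classes lie in $Z(\xi)$. This shows that $[\gamma']\in p(Z(\xi))$. The other two assertions about $\gamma'$ are clear.

Since $y\in Z(\xi)$ and $y(\gamma')>0$, the vector $[\gamma']$ is not in the radical of $p(Z(\xi))$. If the form has rank two, the orthogonal of $[\gamma']$ in $p(Z(\xi))$ is therefore isotropic. A class in $T$ which vanishes on all vertical saddle connections of $X'$ belongs to $Z(\xi)$ and vanishes on $\gamma'$. So Lemma~\ref{lem:periodic} applies to the vertical direction of $X'$.
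\end{proof}

\section{Generating a Heisenberg element}\label{sec:heisenberg}

In this section we fix a degenerate surface $(X,\xi)$ such that $Z=Z(\xi)$ satisfies $\dim p(Z)=3$. The intersection form then has rank two on $Z$. The space $Z$ is defined over $k$, so the radical of $p(Z)$ is spanned by a vector $\beta\in V_k$. We choose $\eta\in Z$ with $p(\eta)=\beta$. Our goal is the following proposition.

\begin{prop}\label{prop:heisenberg}
There is $u\in p(Z)_k\setminus k\beta$ such that $u\beta\in\LL$.
\end{prop}

The statement depends only on $Z$, so we may replace $(X,\xi)$ by a more convenient degenerate surface.

\begin{lem}\label{lem:normalize}
We may assume that $\eta$ vanishes on all horizontal saddle connections of $X$ and that $Y(\xi)$ has a vertical cylinder.
\end{lem}

\begin{proof}
Shear so that $Y(\xi)$ has a vertical cylinder, with core curve $\gamma'$. By Lemma~\ref{lem:vertical}, $\eta(\gamma')=\langle\beta,[\gamma']\rangle=0$. For small $t$, the pair $(X,\xi+t\eta)$ is thus a degenerate surface with the same set $\E$, and $Y(\xi+t\eta)$ still has a vertical cylinder. Choose such a $t$ outside a countable set, so that every $d\in H_1(S,\Sigma;\Z)$ with $(\xi+t\eta)(d)=0$ satisfies $\eta(d)=0$.

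The surface $X'$ given by Lemma~\ref{lem:realize} for $\xi+t\eta$ is vertically periodic, and $\eta$ vanishes on its vertical saddle connections. Rotate $X'$ clockwise by a right angle. By Lemma~\ref{lem:realize}, the rotated surface and the class $y$ form a degenerate surface with the same set $\E$ up to orientation, and hence with the same space $Z$. A further shear produces a vertical cylinder.
\end{proof}

From now on, $(X,\xi+t\eta)$ is a degenerate surface for \emph{every} $t\in\R$. The surfaces $Y_t=Y(\xi+t\eta)$ are obtained from $Y_0$ by twisting its horizontal cylinders. They vary continuously in one stratum and have constant area. Let $\mathcal P$ be the set of those $t$ for which $Y_t$ has a vertical cylinder. By Lemma~\ref{lem:vertical}, $Y_t$ is vertically periodic for $t\in\mathcal P$, and the classes of its vertical core curves lie in
\[
L=p(Z)\cap p(\xi)^\perp=\R p(\xi)\oplus\R\beta.
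\]
This isotropic plane does not depend on $t$. It is spanned by $\beta$ and any one of these classes, so it is defined over $k$. The set $\mathcal P$ contains $0$, and it is open because $\eta$ vanishes on vertical core curves.

Let $\mathcal V\subseteq L_k\setminus k\beta$ be the set of classes of vertical core curves of all the $Y_t$. If $Y_t$ has vertical core curves $\gamma'_l$ and widths $a_l$, then
\begin{equation}\label{eq:drift}
p(\xi)+t\beta=-\sum_l a_l[\gamma'_l],\qquad \langle\xi,y\rangle=\sum_l a_l\,y(\gamma'_l).
\end{equation}

\begin{lem}\label{lem:infinite}
The set $\mathcal V$ is infinite and is not contained in a line.
\end{lem}

\begin{proof}
The second assertion follows from the first equation in \eqref{eq:drift}, since $\mathcal P$ is open. Suppose that $\mathcal V$ is finite. Then the circumferences $y(\gamma'_l)$ take finitely many values, and the number of cylinders is bounded by the topology. By the second equation in \eqref{eq:drift} the widths are bounded, and by the first one $\mathcal P$ is bounded.

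The second equation also shows that each $Y_t$ with $t\in\mathcal P$ has a vertical cylinder of bounded circumference whose width is bounded away from zero. This property passes to limits, so $\mathcal P$ is closed. A nonempty bounded subset of $\R$ cannot be both open and closed.
\end{proof}

\begin{lem}\label{lem:levi}
There is $g\in\Gamma$ which fixes $\beta$, preserves $L$, acts nontrivially on $L$, and acts on $L/\R\beta$ by a positive scalar.
\end{lem}

\begin{proof}
For each $s\in\E$, let $\delta_s$ be an oriented boundary component of a regular neighbourhood of $s$. A mapping class fixing $\Sigma$ pointwise and fixing $\delta_s$ also fixes the class of $s$ in $H_1(S,\Sigma)$. Indeed, if $s$ is closed, then $\delta_s$ is homologous to $\pm s$. Otherwise, $\delta_s$ bounds a disc with two marked points, in which $s$ is the only arc joining them up to isotopy.

We claim that there is $K$ with the following property: for every $t\in\mathcal P$, the curves $\delta_s$ and the vertical core curves of $Y_t$ all have hyperbolic length at most $K$ on some surface of $\tM$. Let $\rho=\frac14\min_{s\in\E}x(s)$. Apply Lemma~\ref{lem:realize} to $\xi+t\eta$, with $\varepsilon$ so small that all vertical saddle connections of $X'$ have length at least $4\varepsilon\rho$. Then stretch $X'$ horizontally until each vertical cylinder is wider than its circumference.

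By the Schwarz lemma, the hyperbolic metric is at most $2|dz|/\mathrm{dist}(z,\Sigma)$ in flat coordinates. The middle curve of each vertical cylinder thus has hyperbolic length at most $4$. We can represent $\delta_s$ by a curve at flat distance $\varepsilon\rho$ from $s$. This curve stays at distance at least $\varepsilon\rho$ from $\Sigma$. Its flat length is at most $2\varepsilon x(s)+\Theta\varepsilon\rho$, where $\Theta$ is the sum of all cone angles. So its hyperbolic length is bounded independently of $t$ and $\varepsilon$, which proves the claim.

By Lemmas~\ref{lem:finite} and~\ref{lem:infinite}, there are $t,t'\in\mathcal P$ and an element of $\Pi$ such that:
\begin{itemize}
\item this element fixes every $\delta_s$ and maps the vertical core curves of $Y_t$ to those of $Y_{t'}$;
\item the sets of classes of these two families of core curves are different.
\end{itemize}
Let $g\in\Gamma$ be its image. The linear form $\zeta\mapsto\langle p(\zeta),\beta\rangle$ on $T$ vanishes on $Z$. It is therefore a linear combination of evaluations on elements of $\E$, so it is invariant, and $g\beta=\beta$. Since $g$ maps some elements of $\mathcal V$ to elements of $\mathcal V$, it preserves $L$. It acts nontrivially on $L$ by the second property. Finally, $\langle y,\cdot\rangle$ vanishes on $\beta$ and is positive on $\mathcal V$, so the eigenvalue of $g$ on $L/\R\beta$ is positive.
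\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:heisenberg}]
The set $\mathfrak u=\LL\cap\Sym^2L_k$ is a $g$-invariant vector space over $\Q$. By Theorem~\ref{thm:wright} and Lemma~\ref{lem:realize}, for every $v\in\mathcal V$ it contains $\alpha v^2$ for some $\alpha\in k^\times$. Let $\lambda\in k$ be the eigenvalue of $g$ on $L/\R\beta$.

If $\lambda=1$, take any $v\in\mathcal V$. Then $gv=v+b\beta$ with $b\neq 0$, and $\mathfrak u$ contains
\[
(g-1)(\alpha v^2)=\alpha b\,(2v+b\beta)\beta.
\]

If $\lambda\neq 1$, let $v_0\in L_k$ be an eigenvector for $\lambda$. By Lemma~\ref{lem:infinite}, some $v\in\mathcal V$ has the form $av_0+b\beta$ with $ab\neq 0$. Let $P$ be the minimal polynomial of $\lambda^2$ over $\Q$. We have $P(\lambda)\neq 0$. Otherwise, the finite set of absolute values of the conjugates of $\lambda$ would be invariant under squaring, which forces $\lambda=1$. The eigenvalues of $g$ on $v_0^2$, $v_0\beta$ and $\beta^2$ are $\lambda^2$, $\lambda$ and $1$. Hence $\mathfrak u$ contains
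\[
P(g)(\alpha v^2)=\alpha b\,\bigl(2aP(\lambda)v_0+bP(1)\beta\bigr)\beta.
\]
In both cases the element obtained has the required form.
\end{proof}

\section{Generating the arithmetic group}\label{sec:arithmetic}

Assume that $r\geq 2$. Let $X$ be given by Lemma~\ref{lem:oneclass}, with horizontal core curves $\gamma_1,\dotsc,\gamma_m$. Put $w=[\gamma_1]$ and write $[\gamma_i]=c_iw$, where $c_i\in k$ is positive. Let $t_i$ and $N=\alpha_0\langle\cdot,w\rangle w$ be as in \eqref{eq:N}. We define
\[
A=\{\alpha\in k\mid\alpha w^2\in\LL\},\qquad F=\{\kappa\in k\mid\kappa A\subseteq A\}.
\]
Then $A$ is a vector space over $\Q$ containing $\alpha_0$, and $F$ is a subfield of $k$. We will show that $F=k$.

\subsection{The polytope of lengths}

Let $\Tw\subseteq T$ be the space of classes vanishing on all horizontal saddle connections of $X$. Its elements are linear combinations of the $\gamma_i^*$ and it contains $y$, so $p(\Tw)=\R w$. Consider
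\[
\Delta=\{\xi\in T\mid\xi(\gamma_1)=1,\ \xi(s)\geq 0\text{ for every horizontal saddle connection }s\}/\Tw.
\]
This is a compact polytope, since the values of $\xi$ along a boundary component of the $i$-th cylinder add up to $c_i$. It has nonempty interior in $\{\xi\in T\mid\xi(\gamma_1)=1\}/\Tw$, because $x/x(\gamma_1)$ satisfies all the inequalities strictly. Every representative $\xi$ of a point of $\Delta$ gives a degenerate surface $(X,\xi)$. The space $Z(\xi)$ is the linear span of the preimage of the smallest face containing this point.

Fix a vertex of $\Delta$, and represent it by a class $\xi$ such that $Y(\xi)$ has a vertical cylinder. Then $Z(\xi)=\R\xi\oplus\Tw$, so
\[
W=p(Z(\xi))=\R p(\xi)\oplus\R w
\]
is a symplectic plane defined over $k$. By Lemma~\ref{lem:vertical}, $Y(\xi)$ is vertically periodic, and the classes of its vertical core curves $\gamma'_l$ lie on the line $W\cap p(\xi)^\perp$. Let $w'\in V_k$ span this line, so that $\langle w,w'\rangle\neq 0$. The vertical cylinders of the surface $X'$ of Lemma~\ref{lem:realize} form a single equivalence class. Let $t'_l$ and $N'=\alpha'\langle\cdot,w'\rangle w'$ be the corresponding data in \eqref{eq:N}, and put
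\[
\kappa=\alpha_0\alpha'\langle w,w'\rangle^2.
\]

Let $e$ be an edge of $\Delta$ at our vertex, and let $Z_e$ be the space $Z(\xi_e)$ for an interior point $\xi_e$ of $e$. Either $p(Z_e)=W$, or $p(Z_e)=W\oplus\R\beta_e$ for a nonzero vector $\beta_e\in W_k^\perp$. In the second case we call $e$ \emph{essential}. The edges at a vertex span the tangent space of the polytope, so the spaces $Z_e$ span $T$. Hence the vectors $\beta_e$ span $W^\perp$, which is a nonzero symplectic space because $r\geq 2$.

\begin{lem}\label{lem:module}
For an essential edge $e$, let $A_e=\{a\in k\mid a\,w\beta_e\in\LL\}$. Then $A_e=cA$ for some $c\in k^\times$. Moreover, $\kappa\in F$.
\end{lem}

\begin{proof}
Write $\beta=\beta_e$. Suppose that $u\beta\in\LL$ with $u\in W_k\oplus k\beta$, and that $\alpha v^2\in\LL$ with $v\in W_k$. Conjugate $u\beta$ by a power of $\exp(\alpha v^2)$ lying in $\Gamma$, and subtract $u\beta$. As all these elements belong to $\nn(k\beta)$, we obtain
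\begin{equation}\label{eq:move}
\alpha\langle u,v\rangle\,v\beta\in\LL.
\end{equation}

Proposition~\ref{prop:heisenberg} provides such a vector $u\notin k\beta$. If $\langle u,w\rangle\neq 0$, apply \eqref{eq:move} with $v=w$. Otherwise, apply it first with $v=w'$ and then with $v=w$. In both cases we find that $A_e\neq 0$. Applying \eqref{eq:move} with $v=w'$ and then with $v=w$ to a multiple of $w\beta$ gives
\begin{equation}\label{eq:inclusion}
\alpha'\langle w,w'\rangle^2\,a\,\alpha\in A_e\quad\text{for all }a\in A_e,\ \alpha\in A.
\end{equation}
Thus $\dim_\Q A\leq\dim_\Q A_e$ and $\kappa A_e\subseteq A_e$.

Now choose an essential edge $e'$ with $\langle\beta_{e'},\beta_e\rangle\neq 0$, and a nonzero $a'\in A_{e'}$. In $\nn(kw)$ we have
\[
[w\beta_e,w\beta_{e'}]=\langle\beta_{e'},\beta_e\rangle w^2,
\]
so $a'\langle\beta_{e'},\beta_e\rangle A_e\subseteq A$. By comparing dimensions, this is an equality. Both assertions follow.
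\end{proof}

\begin{lem}\label{lem:perron}
Let $s$ be a horizontal saddle connection with $\xi(s)>0$, lying between the $i$-th and the $j$-th cylinders. Then $c_i/c_j\in\Q(\kappa)$.
\end{lem}

\begin{proof}
Let $n_{il}$ be the number of intersections of $\gamma_i$ and $\gamma'_l$. All these intersections have the same sign. Consider the nonnegative integer matrix
\[
B_{ji}=\sum_l t'_l\,n_{jl}\,n_{il}\,t_i.
\]
We have $N'Nw'=-\kappa w'$ and $w'(\gamma_i)=c_i\langle w',w\rangle$. Evaluating the first identity on $\gamma_j$ by means of \eqref{eq:N} gives
\[
\sum_i B_{ji}c_i=\kappa c_j.
\]
The support of $B$ is symmetric, so $B$ is a direct sum of irreducible blocks. On each block, $(c_i)$ is a positive eigenvector. By the Perron--Frobenius theorem, $\kappa$ is a simple eigenvalue of the block, so its eigenline is defined over $\Q(\kappa)$. Finally, $s$ has positive length in the vertically periodic surface $Y(\xi)$. Some vertical cylinder crosses it, so $i$ and $j$ belong to the same block.
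\end{proof}

The surface $Y(\xi)$ may be disconnected, so a single vertex may not suffice to generate $k$. We now use all of them.

\begin{prop}\label{prop:field}
We have $F=A=k$.
\end{prop}

\begin{proof}
The field $F$ does not depend on the vertex. Every horizontal saddle connection has positive length at some vertex of $\Delta$. By Lemmas~\ref{lem:module} and~\ref{lem:perron}, $c_i/c_j\in F$ for any two adjacent cylinders. Since $X$ is connected and $c_1=1$, all the $c_i$ belong to $F$.

By \eqref{eq:N}, the class $\sum t_ic_i\,p(\gamma_i^*)$ is a nonzero element of $V$, and it is defined over $F$. It therefore belongs to $V^\sigma$ for every embedding $\sigma$ of $k$ which restricts to the identity on $F$. The conjugates of $V$ are in direct sum, so the only such embedding is the identity. Hence $F=k$, and $A=k$ because $A\neq 0$.
\end{proof}

\subsection{Root subgroups}

We use the following theorem of Tits \cite{Tit76} (see also \cite{BMS67}): if $r\geq 2$, a subgroup of $\Sp(2r,\OO)$ containing a finite-index subgroup of each root subgroup has finite index.

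\begin{proof}[Proof of Theorem~\ref{thm:main} for $r\geq 2$]
Fix a vertex of $\Delta$. By Proposition~\ref{prop:field} and Lemma~\ref{lem:module}, $\LL$ contains $kw^2$ and $kw\beta_e$ for every essential edge $e$. These lines span $\nn(kw)$, so $\nn(kw)\subseteq\LL$. Let $w''\in W_k$ be the image of $w$ under the vertical multitwist. Then $\langle w'',w\rangle\neq 0$ and $\nn(kw'')\subseteq\LL$.

Complete $w$ and a multiple of $w''$ to a symplectic basis of $V_k$ by adding vectors of $W_k^\perp$. The root spaces are the lines $k\,ab$, where $a$ and $b$ are basis vectors, possibly equal, with $\langle a,b\rangle=0$. Those involving $w$ or $w''$ are contained in $\LL$. If $a,b\in W_k^\perp$ and $c\in k$, then $cwa$ and $w''b$ belong to $\LL\cap\nn(ka+kb)$, and
\[
[cwa,w''b]=c\langle w'',w\rangle\,ab.
\]
So $\LL$ contains every root space. The $\OO$-points of a root subgroup form a finitely generated abelian group, so $\Gamma$ contains a finite-index subgroup of each of them. We conclude by Tits's theorem.
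\end{proof}

\section{Orbit closures of rank one}\label{sec:rankone}

Assume that $r=1$. Twists in two non-parallel cylinders give unipotent elements of $\Gamma$ with different fixed lines. So $\Gamma$ is either discrete or dense in $\Sp(V)\cong\SL(2,\R)$. If it is discrete, then it is a lattice. Indeed, the absolute periods give an equivariant map from the unit-area locus of $\M$ to the quotient of $\SL(2,\R)$ by $\Gamma$, which therefore has a finite invariant measure. This proves Theorem~\ref{thm:main} when $k=\Q$.

From now on, $k\neq\Q$. Finite-index subgroups of $\Sp(V_\OO)$ are then not discrete in $\Sp(V)$, so the two alternatives exclude each other. It remains to show that $\Gamma$ either has finite index or is discrete.

\subsection{Period maps near a cusp}

Let $X\in\tM$ be horizontally periodic, with periods $x+iy$. Its horizontal cylinders are all equivalent, as their classes lie on the line $p(y)^\perp$. Let $w\in V_k$ span this line and choose $w'\in V_k$ with $\langle w',w\rangle=1$. For each embedding $\sigma$ of $k$, the $(1,0)$-part of $V^\sigma$ is spanned by $\sigma(w')+\tau_\sigma\sigma(w)$, for a holomorphic map $\tau_\sigma\colon\tM\to\HH$. We write $\tau=\tau_{\id}$. An element of $\Gamma$ which multiplies $w$ by $\lambda$ acts by
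\begin{equation}\label{eq:borel}
\tau_\sigma\mapsto\sigma(\lambda^2)\tau_\sigma+\sigma(b)\qquad\text{for some }b\in k.
\end{equation}

The map $\tau$ identifies each Teichm\"uller disc with $\HH$. Along the disc of a surface, we can thus write $\tau_\sigma=f(\tau)$ with $f\colon\HH\to\HH$ holomorphic. If $\sigma\neq\id$, then $f$ is not an automorphism. Indeed, by the variational formula for periods and the Cauchy--Schwarz inequality, the hyperbolic norm of $f'$ is strictly less than $1$ \cite[Section 2]{For02}.

By Theorem~\ref{thm:wright}, we may change the heights so that the horizontal cylinders of $X$ have commensurable moduli. The surfaces with periods $x+\zeta y$, for $\zeta\in\HH$, then define a holomorphic map from a punctured disc to $\M$. This is a plumbing family, so it extends over the puncture as a family of stable differentials.

Let $\oM$ be a smooth projective compactification of $\M$ whose boundary is a divisor with simple normal crossings. The punctured disc extends to a disc $\mathbb D\to\oM$. Because of the level structure, the local monodromies of $V$ around the boundary are unipotent. Let $D^+$ be the union of the boundary components around which the monodromy is nontrivial. The local system $V$ and the period maps extend over the other components. The centre of $\mathbb D$ lies on $D^+$. Let $D=\bigcup_jD_j$ be the connected component of $D^+$ containing it, and let $U$ be a regular neighbourhood of $D$ meeting no other component of $D^+$.

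Commuting nontrivial unipotent elements of $\SL(2,\R)$ have the same fixed line. The local monodromies along $D$ therefore define a flat line subbundle of $V$ on $U\setminus D$, which is $\R w$ along $\mathbb D$. So the monodromy group $G\subseteq\Gamma$ of $U\setminus D$ preserves $\R w$ and acts as in \eqref{eq:borel}. From now on, we consider only the branches of $(\tau_\sigma)_\sigma$ obtained by analytic continuation inside $U\setminus D$.

Near a point of $D$, let $z_j$ be local equations of the components $D_j$ passing through it. By the nilpotent orbit theorem \cite{Sch73}, each branch has the form
\begin{equation}\label{eq:nilpotent}
\tau_\sigma=\sum_j\sigma(\alpha_j)\frac{\log z_j}{2\pi i}+\text{(holomorphic function)},
\end{equation}
where the $\alpha_j\in k$ are totally positive. Changing the branch multiplies all the $\alpha_j$ by $\lambda^2$. Let $k_0\subseteq k$ be the field generated by the numbers $\lambda^2$ arising from $G$.

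\begin{lem}\label{lem:maximum}
Let $\sigma\neq\id$ be an embedding of $k$ which is the identity on $k_0$. There is $e_\sigma>0$ such that every branch of $\tau_\sigma-e_\sigma\tau$ extends holomorphically across $D$ and is locally constant on $D$. Moreover, $\lambda^2=1$ for every element of $G$.
\end{lem}

\begin{proof}
By the assumption on $\sigma$, the ratio $\sigma(\alpha_j)/\alpha_j$ depends only on $D_j$. Let $e=e_\sigma$ be the least of these finitely many ratios, and put
\[
h=\im(\tau_\sigma-e\tau),\qquad a_j=\sigma(\alpha_j)-e\alpha_j\geq 0.
\]
Changing the branch multiplies $h$ by $\lambda^2$. By \eqref{eq:nilpotent}, $h$ is locally the sum of $-\frac1{2\pi}\sum_j a_j\log|z_j|$ and a pluriharmonic function.

Suppose that $a_j=0$. The function $h/\alpha_j$ is single-valued near $D_j$. It restricts to a plurisuperharmonic function on the compact connected manifold $D_j$, which is not identically $+\infty$ and is therefore constant. Hence $a_l=0$ for every component $D_l$ meeting $D_j$. Since $D$ is connected, all the $a_j$ vanish. So $\tau_\sigma-e\tau$ extends holomorphically across $D$. Its imaginary part is locally constant on $D$, and thus so is the function itself.

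On the disc $\mathbb D$, we have $\tau_\sigma=f(\tau)$ and $\im f(\tau)/\im\tau\to e$ as $\tau\to i\infty$. By Julia's lemma, $\im f(\tau)\geq e\im\tau$ on $\HH$. Equality does not hold identically, as $f$ is not an automorphism. So $h$ is a nonnegative harmonic function on $\mathbb D$ which is not identically zero, and its value at the centre is positive.

This positive value is unchanged by continuation along loops in $D$. The character $\lambda^2$ is trivial on small loops around the $D_j$, so it factors through $\pi_1(U)=\pi_1(D)$. It follows that $\lambda^2=1$ on all of $G$.
\end{proof}

\subsection{The dichotomy}

By Lemma~\ref{lem:maximum}, either $k_0=k$, or $\lambda^2=1$ on $G$. The next two propositions thus complete the proof of Theorem~\ref{thm:main}.

\begin{prop}
If $k_0=k$, then $\Gamma$ has finite index in $\Sp(V_\OO)$.
\end{prop}

\begin{proof}
The nonzero $\Q$-vector space $\{\alpha\in k\mid\alpha w^2\in\LL\}$ is invariant under multiplication by the numbers $\lambda^2$, so it equals $k$. Conjugating by a twist in a non-horizontal cylinder, we see that $\Gamma$ contains finite-index subgroups of the $\OO$-points of two opposite unipotent subgroups. Since $\OO$ has infinitely many units, such subgroups generate a subgroup of finite index, by the theorem of Vaserstein \cite{Vas72,Lie81}.
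\end{proof}

\begin{prop}
If $\lambda^2=1$ on $G$, then $\Gamma$ is discrete in $\Sp(V)$.
\end{prop}

\begin{proof}
Now $k_0=\Q$, so Lemma~\ref{lem:maximum} applies to every $\sigma\neq\id$. The monodromy of $\varphi_\sigma=\tau_\sigma-e_\sigma\tau$ consists in adding the constants $\sigma(b)-e_\sigma b$. It factors through $\pi_1(D)$, and $\varphi_\sigma$ is locally constant on $D$, so it is trivial. Thus $\sigma(b)=e_\sigma b$ for every translation $b$ arising from $G$ and every $\sigma\neq\id$. Any two nonzero translations therefore have a rational ratio. As $G$ is finitely generated, the translations form a cyclic group $b_0\Z$ with $b_0>0$.

By \eqref{eq:nilpotent}, $q=\exp(2\pi i\tau/b_0)$ is a single-valued holomorphic function on $U$ whose zero set is the compact set $D$. Its nearby fibres are compact, so the holomorphic function $\varphi_\sigma$ is locally constant on them. Hence $d\tau_\sigma\wedge d\tau=0$ on an open set, and then on all of $\tM$.

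Fix $\sigma\neq\id$. The map $\tau$ is a submersion, so $\tau_\sigma$ is locally a function of $\tau$. The function $f$ attached to the Teichm\"uller disc of a surface is then locally independent of the surface. As $\tM$ is connected, $\tau_\sigma=f\circ\tau$ for a single $f\colon\HH\to\HH$. It satisfies $f\circ g=\sigma(g)\circ f$ for all $g\in\Gamma$, so the continuous function
\[
\tau\mapsto\frac{|f'(\tau)|\im\tau}{\im f(\tau)}
\]
is $\Gamma$-invariant. It is everywhere less than $1$. It tends to $1$ as $\tau\to i\infty$, because $f(\tau)-e_\sigma\tau$ is a holomorphic function of $q$ near $q=0$. So it is not constant, and $\Gamma$ is not dense.
\end{proof}

\begin{rem}
The second alternative of Theorem~\ref{thm:main} occurs for Teichm\"uller curves with $k\neq\Q$, and for loci of covers of them with moving branch points. We do not know whether there are other examples.
\end{rem}

\section{Monodromy groups in relative cohomology}\label{sec:relative}

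Let $R=T\cap\ker p$ and $T_\OO=T\cap H^1(S,\Sigma;\OO)$. Since the points of $\Sigma$ are labelled, $\Pi$ acts trivially on $R$. Its image $\widehat\Gamma$ in $\GL(T)$ thus lies in the group of automorphisms which are the identity on $R$ and are symplectic on $V$. This group is isomorphic to $\Sp(V)\ltimes\Hom(V,R)$.

\begin{thm}\label{thm:relative}
Assume that $r\geq 2$, or that $r=1$ and $\Gamma$ is not discrete in $\Sp(V)$. Then $\widehat\Gamma$ has finite index in the stabilizer of $T_\OO$ in $\Sp(V)\ltimes\Hom(V,R)$.
\end{thm}

\begin{proof}
By Theorem~\ref{thm:main}, it suffices to show that $\widehat\Gamma\cap\Hom(V,R)$ spans $\Hom(V_k,R_k)$ over $\Q$. Its span is $\Gamma$-invariant, and $\Gamma$ spans $\mathrm{End}_k(V_k)$ over $\Q$. So the span equals $\Hom(V_k,R'_k)$ for a subspace $R'\subseteq R$ defined over $k$, and $\Pi$ acts on $T/R'$ through $\Gamma$.

The group $\Gamma$ is an irreducible lattice in $\prod_\sigma\Sp(V^\sigma)$, which has real rank at least two. Its first cohomology with coefficients in any finite-dimensional real representation vanishes \cite[Chapter IX]{Mar91}. Hence $R/R'$ has an invariant complement in $T/R'$. If $R'\neq R$, we obtain a nonzero $\Pi$-invariant linear form $\psi$ on $T$. The map $X\mapsto(\psi(x),\psi(y))$ is then defined on $\M$, is $\SL(2,\R)$-equivariant, and is nonzero almost everywhere. It yields a nonzero finite invariant measure on $\R^2\setminus\{0\}$, which does not exist. So $R'=R$.
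\end{proof}

\end{document}
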